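\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathrm M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\begin{document}
\title{Sharp bounds for convex polygon multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<\infty$ we determine, up to constants, the largest possible $L^p(\R^2)$ norm of the Fourier restriction to a convex polygon with $N$ sides. It is $(\log N)^{|1/2-1/p|}$ for $4/3<p<4$, it is $\log N$ at the two endpoints, and it is $N^{4|1/2-1/p|-1}$ for all other exponents. The upper bounds need no assumption on side lengths or angles, and the regular polygon attains each of them. We also prove a sharp restricted type estimate at $p=4$. The main tool is an exact quartic identity, in the spirit of Cotlar's identity for the Hilbert transform, which depends only on convexity.
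\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and main results}

By Fefferman's theorem \cite{Fef}, the characteristic function of the disc is a Fourier multiplier of $L^p(\R^2)$ only for $p=2$. A convex polygon $P$ is a finite intersection of half-planes, so the operator
\[
T_Pf=(\ind_P\widehat f\,)^\vee
\]
is bounded for all $1<p<\infty$. Polygons approximate the disc, and so for $p\neq2$ these norms cannot stay bounded as the number of sides grows. The multiplier problem for the polygon asks for their rate of growth.

For the regular $N$-gon $\mathcal P_N$, C\'ordoba \cite{Cor} obtained a bound by a power of $\log N$ when $4/3<p<4$. Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR} sharpened it to the upper estimate in
\begin{equation}\label{e:old}
(\log N)^{|\frac12-\frac1p|}\lesssim\|T_{\mathcal P_N}:L^p(\R^2)\|\lesssim_p(\log N)^{4|\frac12-\frac1p|},\qquad \tfrac43<p<4.
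\end{equation}
The lower estimate comes from Besicovitch sets. The authors of \cite{ADHPR} point out that regularity may be relaxed to a well-distribution condition on the sides; see also the survey \cite{DPP}. More recently, Carbery and Seeger \cite{CS} showed that the disc multiplier mollified at scale $\delta$ has $L^4$ norm comparable to $\log(1/\delta)$. For $4/3<p<4$ their estimates leave the same gap as \eqref{e:old}. Smooth multipliers associated with general convex domains were studied by Seeger and Ziesler \cite{SZ}.

In this paper we close the gap in \eqref{e:old}, remove all assumptions on the shape of the polygon, and cover every exponent.

\subsection*{The polygon multiplier in the full range}
For $N\geq3$ define
\[
\mathsf c_p(N)=\begin{cases}
(\log N)^{\frac12-\frac1p}\min\Big\{\log N,\dfrac1{4-p}\Big\}^{\frac34},&2\leq p\leq4,\\[2mm]
N^{1-\frac4p},&4<p<\infty,
\end{cases}
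\]
so that $\mathsf c_4(N)=\log N$. For $1<p<2$ let $\mathsf c_p(N)=\mathsf c_{p'}(N)$.

\begin{theorem}\label{t:main}
Let $1<p<\infty$ and $N\geq3$. Every convex polygon $P$ with at most $N$ sides satisfies
\[
\|T_P:L^p(\R^2)\|\lesssim\mathsf c_p(N),
\]
and the regular $N$-gon satisfies $\|T_{\mathcal P_N}:L^p(\R^2)\|\gtrsim\mathsf c_p(N)$. The implicit constants are absolute for $4/3\leq p\leq4$, and depend only on $p$ otherwise.
\end{theorem}

Thus for fixed $4/3<p<4$ the correct exponent in \eqref{e:old} is the one on the left. Theorem \ref{t:main} also describes the transition to the endpoints, where the correct exponent is the one on the right.

\subsection*{A restricted type endpoint}
In the open range the upper bound follows from an estimate at $p=4$.

\begin{theorem}\label{t:rest}
If $P$ is a convex polygon with at most $N$ sides, then
\[
\|T_Pf\|_4^4\lesssim(\log N)\,\|f\|_\infty^2\|f\|_2^2,\qquad f\in L^2(\R^2)\cap L^\infty(\R^2).
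\]
The dependence on $N$ is best possible.
\end{theorem}

In particular $T_P$ maps $L^{4,1}$ to $L^4$, and is of weak type $(4/3,4/3)$, with norm $O((\log N)^{1/4})$.

\subsection*{A quartic identity in place of directional square functions}
The proof of \eqref{e:old} composes several directional estimates, each of which costs a logarithm. We use no directional maximal or square function. Instead, in Section \ref{s:id} we express $\|T_Pf\|_4^4$ through the Hilbert transform in one fixed direction. The model is Cotlar's identity \cite{Cot}. The single logarithm comes from a Rademacher--Menshov decomposition of pairs of sides. Arguments in $L^4$ for this circle of problems go back to \cite{Fef2,Cor}, and the order of a quadruple of frequencies is also exploited in \cite{CDW}.

To obtain Theorem \ref{t:rest} we need $f$ to vanish where the horizontal maximal function of $|T_Pf|^2$ is large. In Section \ref{s:log} we arrange this by a small correction of $f$, found as a fixed point.

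For $p>4$, interpolation with the trivial bound would lose a power of $\log N$. Section \ref{s:pol} avoids this loss by an induction on the number of sides, with a broad--narrow dichotomy as in \cite{BG}. There the corrections must preserve a one-sided spectrum, and we borrow the outer function cutoffs of Bourgain \cite{Bou} and Kislyakov and Xu \cite{KX}. For fixed point methods in that theory see \cite{KS}. Section \ref{s:low} contains the lower bounds.

\section{A quartic identity for convex polygons}\label{s:id}

In this section we prove the identity on which Theorem \ref{t:rest} rests, and deduce the case $p=4$ of the upper bound in Theorem \ref{t:main}. Since $T_P$ is self-adjoint, we take $p\geq2$ from now on.

\subsection{Notation and reduction to epigraphs}\label{ss:not}
We write $z=(x,t)$ for points, $\zeta=(\xi,\tau)$ for frequencies, and $\widehat f(\zeta)=\int f(z)e^{-2\pi iz\cdot\zeta}\dd z$. The spectrum of $f$ is the support of $\widehat f$. For an interval $J$, let $\Pi_J$ be the Fourier restriction to $J\times\R$, and let $\Pi_+=\Pi_{(0,\infty)}$. By $\M$ we denote the centered Hardy--Littlewood maximal operator \emph{in the variable $x$}.

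Half-plane projections are bounded on $L^p$ for $1<p<\infty$ and are of weak type $(1,1)$, uniformly in the half-plane. We also use Rubio de Francia's theorem \cite{RdF}: for any family $\mathcal J$ of intervals with disjoint interiors,
\begin{equation}\label{e:rdf}
\Big\|\Big(\sum_{J\in\mathcal J}|\Pi_Jf|^2\Big)^{\frac12}\Big\|_p\lesssim_p\|f\|_p,\qquad2\leq p<\infty.
\end{equation}

Let $I$ be the projection of $P$ on the $\xi$-axis, and let $\gamma\leq\widetilde\gamma$ describe the lower and upper boundary of $P$. Almost everywhere,
\[
\ind_P=\ind_{\{\xi\in I,\ \tau\geq\gamma(\xi)\}}+\ind_{\{\xi\in I,\ \tau\leq\widetilde\gamma(\xi)\}}-\ind_{I\times\R}.
\]
By reflection, it suffices to prove upper bounds for the Fourier restriction $T$ to
\[
\Omega=\{(\xi,\tau):\xi\in I,\ \tau\geq\gamma(\xi)\}.
\]
Here $\gamma$ is convex. Adding subdivision points, we may assume that it is affine on each of $2^n$ consecutive intervals $I_1,\dots,I_{2^n}$ partitioning $I$, where $n=\lceil\log_2N\rceil$.

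For $0\leq l\leq n$, let $\mathcal D_l$ be the partition of $I$ into $2^l$ intervals, each made of $2^{n-l}$ consecutive $I_j$. For $l<n$, each $J\in\mathcal D_l$ has a left child $J^-$ and a right child $J^+$ in $\mathcal D_{l+1}$. The \emph{chord} of an interval $J\subset I$ is the line through the endpoints of the graph of $\gamma$ over $J$. Let $S_J$ be the projection onto the half-plane above this line. Then $\Pi_{I_j}T=S_{I_j}\Pi_{I_j}$.

\subsection{The identity}
Let $f\in L^2$ with $\widehat f\in L^1$. Put $u=Tf$ and $u_J=\Pi_Ju$. For $a,b$ in the span of $f$ and $u$, define
\[
B_{a,b}(g,h)=\int_{\R^2}\Pi_+(g\overline a)\,h\overline b,\qquad
\Lambda(a,b)=\sum_{j<k}\big[B_{a,b}(u_{I_k},u_{I_j})-B_{a,b}(u_{I_j},u_{I_k})\big].
\]
Note that no frequency projection $\Pi_{I_j}$ falls on $a$ or $b$.

\begin{proposition}\label{p:id}
With this notation,
\[
\|u\|_4^4=\sum_j\|u_{I_j}\|_4^4+4\Re\big[2\Lambda(f,u)-\Lambda(f,f)\big].
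\]
\end{proposition}

\begin{proof}
Let $\Gamma=\{(\zeta_1,\dots,\zeta_4):\zeta_1+\zeta_4=\zeta_2+\zeta_3\}$, with the measure $\mathrm d\zeta_1\,\mathrm d\zeta_2\,\mathrm d\zeta_4$. Let $\Gamma_0\subset\Gamma$ be the set where $\xi_1<\xi_2<\xi_4$, or equivalently $\xi_1<\xi_3<\xi_4$. The integrals below converge absolutely, because all Fourier transforms lie in $L^1\cap L^2$.

Fix $j<k$, and assign the frequency $\zeta_1$ to $u_{I_j}$ and $\zeta_4$ to $u_{I_k}$. Then $B_{a,b}(u_{I_k},u_{I_j})$ is an integral over $\{\xi_2<\xi_4\}$, and $B_{a,b}(u_{I_j},u_{I_k})$ is the same integral over $\{\xi_2<\xi_1\}$. Hence
\[
\Lambda(a,b)=\int_{\Gamma_1}\widehat u(\zeta_1)\,\overline{\widehat a(\zeta_2)}\,\overline{\widehat b(\zeta_3)}\,\widehat u(\zeta_4),
\]
where $\Gamma_1$ is the part of $\Gamma_0$ on which $\xi_1$ and $\xi_4$ lie in different intervals $I_j$. In particular $\Lambda$ is symmetric.

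Suppose that $(\zeta_1,\dots,\zeta_4)\in\Gamma_0$ and $\zeta_1,\zeta_4\in\Omega$. The points $\zeta_2$ and $\zeta_3$ are symmetric about the midpoint of the segment $[\zeta_1,\zeta_4]$, so one of them lies on or above this segment. By convexity, that point belongs to $\Omega$. The Fourier transform of $f-u$ vanishes on $\Omega$. Therefore $\Lambda(f-u,f-u)=0$, that is,
\[
\Lambda(u,u)=2\Lambda(f,u)-\Lambda(f,f).
\]

Finally, split $\Gamma$ into four parts according to which $\xi_i$ is smallest. The part where $\xi_1$ is smallest is $\Gamma_0$. The symmetries of $\Gamma$ give, whenever $\widehat v\in L^1\cap L^2$,
\[
\|v\|_4^4=4\Re\int_{\Gamma_0}\widehat v(\zeta_1)\,\overline{\widehat v(\zeta_2)}\,\overline{\widehat v(\zeta_3)}\,\widehat v(\zeta_4).
\]
On $\Gamma_0$, if $\xi_1,\xi_4\in I_j$ then also $\xi_2,\xi_3\in I_j$. Applying the last formula to $u$ and to each $u_{I_j}$, we obtain $\|u\|_4^4-\sum_j\|u_{I_j}\|_4^4=4\Re\Lambda(u,u)$.
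\end{proof}

\subsection{The strong type estimate on $L^4$}
By \eqref{e:rdf}, the diagonal term satisfies
\begin{equation}\label{e:diag}
\sum_j\|u_{I_j}\|_4^4\lesssim\sum_j\|\Pi_{I_j}f\|_4^4\lesssim\|f\|_4^4.
\end{equation}
For each pair $j<k$ there is exactly one $J\in\mathcal D_0\cup\dots\cup\mathcal D_{n-1}$ with $I_j\subset J^-$ and $I_k\subset J^+$. Hence
\begin{equation}\label{e:rm}
\Lambda(a,b)=\sum_{l=0}^{n-1}\sum_{J\in\mathcal D_l}\big[B_{a,b}(u_{J^+},u_{J^-})-B_{a,b}(u_{J^-},u_{J^+})\big].
\end{equation}
We have $|B_{a,b}(g,h)|\leq\|ga\|_2\|hb\|_2$. For each $l$, apply Cauchy--Schwarz in $J$, H\"older's inequality and \eqref{e:rdf}. This gives $|\Lambda(a,b)|\lesssim n\|u\|_4^2\|a\|_4\|b\|_4$. By Proposition \ref{p:id}, the ratio $r=\|u\|_4/\|f\|_4$ satisfies $r^4\lesssim1+nr^3+nr^2$. Thus $r\lesssim n$, and
\begin{equation}\label{e:L4}
\|T_P:L^4(\R^2)\|\lesssim\log N.
\end{equation}

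\section{The logarithmic range}\label{s:log}

We now prove the estimate of Theorem \ref{t:rest} and the upper bound of Theorem \ref{t:main} for $2\leq p\leq4$. The proofs of the three lemmata involved are deferred to \S\ref{ss:lem3}.

\subsection{Main line of proof of Theorem \ref{t:rest}}
The first lemma is a standard consequence of Calder\'on--Zygmund theory on the line.

\begin{lemma}\label{l:cz}
Let $0\leq w\in L^1(\R)$ and $\lambda>0$. If $h\in L^2(\R)$ vanishes on $\{\M w>\lambda\}$, then $\int|\Pi_+h|^2w\lesssim\lambda\|h\|_2^2$.
\end{lemma}

The second lemma allows us to apply the first with $w=|Tf|^2$. Fix a smooth $\psi\geq0$ with integral $1$, supported in the unit disc, and let $\psi_\eps=\eps^{-2}\psi(\cdot/\eps)$.

\begin{lemma}\label{l:fix}
There is an absolute constant $\lambda_0$ with the following property. For every $\eps>0$ and $f\in L^2(\R^2)$ with $|f|\leq1$, there is $g=\phi f$, with $0\leq\phi\leq1$, such that $\|f-g\|_2\leq\frac14\|f\|_2$ and $F=\psi_\eps*g$ vanishes on $\{\M(|TF|^2)>\lambda_0\}$.
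\end{lemma}

Let $A$ be the least constant such that $\|Tf\|_4\leq A\|f\|_2^{1/2}$ for all $f\in L^2$ with $|f|\leq1$. It is finite because $T$ is bounded on $L^4$. Given such an $f$ and $\eps>0$, take $g$ and $F$ from Lemma \ref{l:fix}. Then $|F|\leq1$, $\|F\|_2\leq\|f\|_2$ and $\widehat F\in L^1$.

We apply Proposition \ref{p:id} to $F$, with $u=TF$. Lemma \ref{l:cz}, used on each horizontal line, gives
\[
|B_{F,u}(h_1,h_2)|\leq\big\|u\,\Pi_+(h_1\overline F)\big\|_2\|h_2\|_2\lesssim\|h_1\|_2\|h_2\|_2.
\]
The same bound is immediate for $B_{F,F}$. By \eqref{e:rm} and Plancherel's theorem,
\[
|\Lambda(F,u)|+|\Lambda(F,F)|\lesssim\sum_{l=0}^{n-1}\sum_{J\in\mathcal D_l}\|u_{J^-}\|_2\|u_{J^+}\|_2\leq n\|f\|_2^2.
\]
Together with \eqref{e:diag}, this yields $\|TF\|_4^4\lesssim n\|f\|_2^2$. Since $|f-g|\leq1$,
\[
\|\psi_\eps*Tf\|_4\leq\|TF\|_4+\|T(f-g)\|_4\leq\Big(Cn^{\frac14}+\frac A2\Big)\|f\|_2^{\frac12}.
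\]
Letting $\eps\to0$, we get $A\leq2Cn^{1/4}$. This proves the estimate of Theorem \ref{t:rest}.

\subsection{The upper bound for $2\leq p\leq4$}\label{ss:int}
To track the dependence on $p$, we interpolate by means of an elementary inequality.

\begin{lemma}\label{l:sum}
Let $p\geq2$, $0<\eps\leq1$ and $\beta>1$. For complex numbers $g_k$, $k\in\mathbb Z$,
\[
\Big(\sum_k|g_k|\Big)^p\leq\Big(\frac2{1-\beta^{-1/(p+1)}}\Big)^p\sum_k\big(\beta^{-k}|g_k|^{p+\eps}+\beta^k|g_k|^{p-\eps}\big).
\]
\end{lemma}

Write $L=\log N$. Suppose that $|h|$ is constant up to a factor $2$ on the set where $h\neq0$. Then Theorem \ref{t:rest}, the $L^2$ bound and H\"older's inequality give
\[
\|T_Ph\|_q\lesssim L^{\frac12-\frac1q}\|h\|_q,\qquad2\leq q\leq4.
\]
Let $p=4-\eps$ with $0<\eps\leq1$, and let $f_k=f\ind_{\{2^k\leq|f|^\eps<2^{k+1}\}}$. Each $f_k$ is a sum of $O(1/\eps)$ disjointly supported functions $h$ as above. By the triangle and H\"older inequalities, $g_k=\eps^{3/4}L^{-1/2}T_Pf_k$ satisfies
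\[
\|g_k\|_{p\pm\eps}^{p\pm\eps}\lesssim L^{-1}\|f_k\|_{p\pm\eps}^{p\pm\eps}\lesssim L^{-1}2^{\pm k}\|f_k\|_p^p.
\]
Integrating Lemma \ref{l:sum} with $\beta=2$, we find $\|\sum_kg_k\|_p^p\lesssim L^{-1}\|f\|_p^p$. In other words,
\[
\|T_P:L^p(\R^2)\|\lesssim(4-p)^{-\frac34}L^{\frac12-\frac1p},\qquad3\leq p<4.
\]
This is the required bound when $1/L\leq4-p\leq1$. If $4-p\leq1/L$, then $\mathsf c_p(N)\simeq L$, and it suffices to interpolate \eqref{e:L4} with the $L^2$ bound. For $2\leq p\leq3$, apply the Riesz--Thorin theorem between $2$ and $3$.

\subsection{Proof of the lemmata}\label{ss:lem3}

\begin{proof}[Proof of Lemma \ref{l:cz}]
Outside the open set $U=\{\M w>\lambda\}$ we have $w\leq\lambda$ almost everywhere. Decompose $U$ into Whitney intervals $Q$ with $|Q|\leq\operatorname{dist}(Q,\R\setminus U)\leq4|Q|$. Then $\int_Qw\lesssim\lambda|Q|$. Since $h$ vanishes on $U$, the smoothness of the Hilbert kernel gives $|\Pi_+h(x)|\leq|\Pi_+h(x')|+C\M h(x')$ for $x,x'\in Q$. Therefore
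\[
\int_Q|\Pi_+h|^2w\lesssim\lambda\int_Q\big(|\Pi_+h|^2+(\M h)^2\big),
\]
and we sum in $Q$.
\end{proof}

The following form of Schauder's fixed point theorem will be used twice. Let $\mathcal K$ be a nonempty, closed, bounded, convex subset of a separable Hilbert space. A map $\mathcal K\to\mathcal K$ which is sequentially continuous from the weak topology to the norm topology is norm continuous and has compact range, so it has a fixed point. Continuity will be checked through the following observation:
\begin{equation}\label{e:cpt}
|g_i|\leq|f|,\quad g_i\to g\text{ weakly in }L^2\quad\Longrightarrow\quad\|k*g_i-k*g\|_2\to0.
\end{equation}
Here $f\in L^2$ and $k$ is a Schwartz function. Indeed, the convolutions converge pointwise and are dominated by $|k|*|f|\in L^2$.

\begin{proof}[Proof of Lemma \ref{l:fix}]
Let $\mathcal K=\{g\in L^2:|g|\leq|f|\}$. For $g\in\mathcal K$, put
\[
u_g=T(\psi_\eps*g)=\psi_\eps*Tg,\qquad W_g(z)=\sup_{|h|\leq\eps}|u_g(z+h)|^2,
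\]
and, with $\lambda$ to be chosen,
\[
\phi_g=\min\big\{1,(2-\lambda^{-1}\M W_g)_+\big\}.
\]
The function $W_g(z)$ is bounded by a constant times the average of $|Tg|^2$ over the disc of radius $2\eps$ about $z$. Hence $\|W_g\|_1\lesssim\|f\|_2^2$. By the weak type $(1,1)$ of $\M$,
\[
\|f-\phi_gf\|_2^2\leq|\{\M W_g>\lambda\}|\leq C\lambda^{-1}\|f\|_2^2.
\]
We choose $\lambda=16C$.

Suppose that $g_i\to g$ weakly in $\mathcal K$. By \eqref{e:cpt}, $u_{g_i}\to u_g$ in $L^2$. These functions are uniformly bounded and uniformly Lipschitz, so the convergence is uniform. Then $W_{g_i}$, $\M W_{g_i}$ and $\phi_{g_i}$ converge uniformly too, and $\phi_{g_i}f\to\phi_gf$ in $L^2$. Thus $g\mapsto\phi_gf$ has a fixed point $g$.

If $F(z)\neq0$, then $\phi_g(z')>0$ for some $z'$ with $|z-z'|\leq\eps$. Consequently $\M(|u_g|^2)(z)\leq\M W_g(z')<2\lambda$, and we may take $\lambda_0=2\lambda$.
\end{proof}

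\begin{proof}[Proof of Lemma \ref{l:sum}]
Let $\Sigma\in(0,\infty)$ be the sum on the right, and define $k_0\in\R$ by $\beta^{k_0}=\Sigma^{\eps/p}$. For $k\geq k_0$ use $|g_k|^{p-\eps}\leq\beta^{-k}\Sigma$, and for $k<k_0$ use $|g_k|^{p+\eps}\leq\beta^k\Sigma$. In both cases $|g_k|\leq\beta^{-|k-k_0|/(p+1)}\Sigma^{1/p}$. Now sum the two geometric series.
\end{proof}

\section{The polynomial range}\label{s:pol}

This section is devoted to the upper bound in Theorem \ref{t:main} for $p>4$. Implicit constants may depend on $p$. For $\vec f=(f_j)$, we write $|\vec f|$ for the pointwise $\ell^2$ norm and $\|\vec f\|_q$ for the $L^q$ norm of $|\vec f|$.

\subsection{Systems of triangles}
Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac13,\frac13]$ and $\chi(s)+\chi(1-s)=1$ on $[0,1]$. Let $R=1+3\max|\gamma|$.

A \emph{system of size $m$} consists of intervals $J_1,\dots,J_m\subset I$, with disjoint interiors and ordered from left to right, and of subintervals $K_j=[\alpha_j,\alpha_j+d_j]\subset J_j$. Given a system, let $\mathcal H_j$ be the space of $L^2$ functions with spectrum in $\{\xi\geq\alpha_j\}$. Call $\vec f$ \emph{admissible} if $f_j\in\mathcal H_j$ for all $j$. Define
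\[
G_j=S_{K_j}-S_{J_j},\qquad\widehat{k_j}(\xi,\tau)=\chi\Big(\frac{\xi-\alpha_j}{d_j}\Big)\chi\Big(\frac\tau R\Big),\qquad U\vec f=\sum_jG_j(k_j*f_j).
\]
Note that $\|k_j\|_1\lesssim1$. If $\vec f$ is admissible, the spectrum of $G_j(k_j*f_j)$ lies over $K_j$, between the chords of $K_j$ and $J_j$. It is therefore contained in the convex hull $C_j$ of the graph of $\gamma$ over $J_j$.

\begin{proposition}\label{p:sys}
Let $4<p<\infty$. For every system of size $m$ and every admissible $\vec f$, we have $\|U\vec f\|_p\lesssim m^{1-4/p}\|\vec f\|_p$.
\end{proposition}

We first deduce the bound for $T$. By telescoping,
\[
T=S_I\Pi_I+\sum_{l=0}^{n-1}\sum_\pm\sum_{J\in\mathcal D_l}(S_{J^\pm}-S_J)\Pi_{J^\pm}.
\]
Fix $l$ and a sign. The intervals $J\in\mathcal D_l$, with the subintervals $J^\pm$, form a system of size $2^l$. On $K_j$ we have
\[
1=\chi\Big(\frac{\xi-\alpha_j}{d_j}\Big)+\chi\Big(\frac{\alpha_j+d_j-\xi}{d_j}\Big),
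\]
and $\chi(\tau/R)=1$ on $C_j$. So the innermost sum, applied to $f$, is $U\vec f$ with $f_j=\Pi_{K_j}f$, plus a term which has the same form after the reflection $\xi\mapsto-\xi$. By Proposition \ref{p:sys} and \eqref{e:rdf},
\[
\|T:L^p(\R^2)\|\lesssim\sum_{l=0}^n2^{l(1-\frac4p)}\lesssim N^{1-\frac4p}.
\]

\subsection{Main line of proof of Proposition \ref{p:sys}}
We need cutoffs which preserve admissibility. For $W\geq0$ with $\log_+W\in L^2(\R^2)$, let
\[
\Phi[W]=\exp(-2\Pi_+\log_+W).
\]
On almost every horizontal line this is a bounded outer function of the upper half-plane. Hence
\[
|\Phi[W]|=\min\{1,1/W\},\qquad\Phi[W]\,\mathcal H_j\subset\mathcal H_j.
\]
Since $e^{-w}$ is $1$-Lipschitz on $\{\Re w\geq0\}$,
\begin{equation}\label{e:outer}
\begin{split}
\|\Phi[W]-\Phi[W']\|_2&\leq2\|\log_+W-\log_+W'\|_2,\\
\|1-\Phi[W]\|_2^2&\leq4\|\log_+W\|_2^2\lesssim\|W\|_{1,\infty}.
\end{split}
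\end{equation}

Fix a system of size $m$, an admissible $\vec f$ with $|\vec f|\leq1$, and $\eta>0$. An admissible $\vec g$ is called an \emph{$\eta$-correction} of $\vec f$ if $|g_j|\leq|f_j|$ for all $j$ and $\|\vec f-\vec g\|_2\leq\eta\|\vec f\|_2$. The next two lemmata are proved in \S\ref{ss:lem4}.

\begin{lemma}\label{l:bdd}
There is an $\eta$-correction $\vec g$ of $\vec f$ with $\|U\vec g\|_\infty\lesssim_\eta m$.
\end{lemma}

\begin{lemma}\label{l:bil}
Let $1\leq j_0<m$, $X=\{j\leq j_0\}$ and $Y=\{j>j_0\}$. Let $U_X$ and $U_Y$ be the corresponding parts of the sum defining $U$. There is an $\eta$-correction $\vec g$ of $\vec f$ with
\[
\|U_X\vec g\cdot U_Y\vec g\|_2^2\lesssim_\eta\|\vec f\|_2^2.
\]
\end{lemma}

Let $\mathsf A(m)$ be the least constant such that
\[
\|U\vec f\|_p\leq\mathsf A(m)\|\vec f\|_\infty^{1-\frac2p}\|\vec f\|_2^{\frac2p}
\]
for all systems of size at most $m$ and all bounded admissible $\vec f$. The triangle inequality gives $\mathsf A(m)\lesssim m$. We claim that
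\begin{equation}\label{e:A}
\mathsf A(m)\lesssim m^{1-\frac4p}.
\end{equation}

Take a system of size between $2$ and $2m$, split it into $X$ and $Y$ of size at most $m$, and normalize $\|\vec f\|_\infty=1$. Let $\delta>0$ be small and $\eta=\delta^{p/2}$. Let $\vec g$ and $\vec h$ be the corrections given by Lemma \ref{l:bdd} and Lemma \ref{l:bil} respectively. Then $E=|U(\vec f-\vec g)|+|U(\vec f-\vec h)|$ satisfies
\[
\|E\|_p\leq4\delta\,\mathsf A(2m)\|\vec f\|_2^{2/p}.
\]
Write $a=U_X\vec h$ and $b=U_Y\vec h$. According to whether or not $\min\{|a|,|b|\}\leq\delta\max\{|a|,|b|\}$, we see that
\[
|a+b|\leq(1+\delta)\max\{|a|,|b|\}+2\delta^{-\frac12}|ab|^{\frac12}.
\]
Since $|U\vec f|\leq E+\min\{|U\vec g|,|a+b|\}$, it follows that
\[
|U\vec f|\leq E+(1+\delta)\max\{|a|,|b|\}+C_\delta\min\{m,|ab|^{\frac12}\}.
\]
Now $\|a\|_p^p+\|b\|_p^p\leq\mathsf A(m)^p\|\vec f\|_2^2$, while
\[
\int\min\{m,|ab|^{\frac12}\}^p\leq m^{p-4}\|ab\|_2^2\lesssim_\delta m^{p-4}\|\vec f\|_2^2.
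\]
Therefore
\[
\mathsf A(2m)\leq4\delta\,\mathsf A(2m)+(1+\delta)\mathsf A(m)+C_\delta m^{1-\frac4p}.
\]
Choose $\delta<1/4$ with $(1+\delta)/(1-4\delta)<2^{1-4/p}$ and iterate. This proves \eqref{e:A} for every $p>4$.

It remains to pass to an arbitrary admissible $\vec f$. Let
\[
\Phi_k=\Phi[2^{-k}|\vec f|],\qquad\vec f^{\,k}=(\Phi_{k+1}-\Phi_k)\vec f,\qquad e_k=\int_{\{|\vec f|>2^k\}}|\vec f|^2.
\]
Each $\vec f^{\,k}$ is admissible, and $|\vec f^{\,k}|\leq3\cdot2^k$. By \eqref{e:outer},
\[
\|(1-\Phi_k)\vec f\|_2^2\lesssim4^k\|1-\Phi_k\|_2^2+e_k\lesssim e_k.
\]
Thus $\|\vec f^{\,k}\|_2^2\lesssim e_k$, and $\sum_k\vec f^{\,k}=\vec f$ in $L^2$. Let $\eps=\min\{1,(p-4)/2\}$. Applying \eqref{e:A} with the exponents $p\pm\eps$, we get
\[
\|m^{-1}U\vec f^{\,k}\|_{p\pm\eps}^{p\pm\eps}\lesssim m^{-4}2^{\pm\eps k}2^{k(p-2)}e_k.
\]
Lemma \ref{l:sum} with $\beta=2^\eps$ now gives
\[
\|m^{-1}U\vec f\|_p^p\lesssim m^{-4}\sum_k2^{k(p-2)}e_k\lesssim m^{-4}\|\vec f\|_p^p,
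\]
which proves Proposition \ref{p:sys}.

\subsection{Proof of the lemmata}\label{ss:lem4}

\begin{proof}[Proof of Lemma \ref{l:bdd}]
We correct each coordinate separately, by a variant of the duality argument of Davie and {\O}ksendal \cite{DO}. Fix $j$, write $f=f_j$ and $G=G_j$, and let $\mathcal K=\{g\in\mathcal H_j:|g|\leq|f|\}$. For $\lambda,\kappa>0$, let $g$ minimize over $\mathcal K$ the convex functional
\[
\mathcal J(g)=\|f-g\|_2^2+\kappa\|(|Gg|-\lambda)_+\|_2^2.
\]
Put $\mu=\kappa(|Gg|-\lambda)_+Gg/|Gg|$, which belongs to $L^1\cap L^2$. Since $G$ is self-adjoint, minimality gives
\[
\Re\langle f-g,g'-g\rangle\leq\Re\langle G\mu,g'-g\rangle,\qquad g'\in\mathcal K.
\]
Also $\langle G\mu,g\rangle=\lambda\|\mu\|_1+\kappa\|(|Gg|-\lambda)_+\|_2^2$. Take $g'=\Phi f$ with $\Phi=\Phi[|G\mu|]$. Then
\[
\mathcal J(g)+\lambda\|\mu\|_1\leq\|f-g\|_2\|1-\Phi\|_2+\big\|\min\{|G\mu|,1\}\big\|_2\|f\|_2\lesssim\|\mu\|_1^{\frac12}\|f\|_2.
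\]
In the last step we used the weak type $(1,1)$ of $G$, \eqref{e:outer}, and $\|f-g\|_2\leq2\|f\|_2$. It follows that $\mathcal J(g)\leq C\lambda^{-1}\|f\|_2^2$, with $C$ absolute.

Choose $\lambda=C\eta^{-2}$, let $\kappa\to\infty$, and pass to a weak limit in $\mathcal K$. By weak lower semicontinuity, the limit $g_j$ satisfies $\|f_j-g_j\|_2\leq\eta\|f_j\|_2$ and $|G_jg_j|\leq\lambda$. Hence $|U\vec g|\leq\sum_j\|k_j\|_1\|G_jg_j\|_\infty\lesssim\lambda m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:bil}]
Let $\mathcal K$ be the set of admissible $\vec g$ with $|g_j|\leq|f_j|$ for all $j$. For $\vec g\in\mathcal K$, put
\[
F_j=k_j*g_j,\qquad a_j=S_{K_j}F_j,\qquad b_j=S_{J_j}F_j,\qquad v_j=a_j-b_j.
\]
These functions have spectrum in $K_j\times[-R,R]$ and $L^2$ norm $O(\|g_j\|_2)$. The spectrum of $v_j$ lies in $C_j$.

\subsubsection*{A bilinear form of the identity}
For $Z\in\{X,Y\}$, define the real function
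\[
w_Z=\sum_{\substack{i,j\in Z\\i\neq j}}v_i\overline{v_j}+2\sum_{j\in Z}\big(|a_j|^2+|b_j|^2\big)\geq|U_Z\vec g|^2.
\]
Also let
\[
s_X=2\sum_{j\in X}F_j\,\overline{(a_j+b_j)},\qquad s_Y=2\sum_{j\in Y}(a_j+b_j)\,\overline{F_j}.
\]
Let $\sigma$ be the slope of a supporting line of $\gamma$ at the right endpoint of $J_{j_0}$. We claim that, within the half-plane $\{\xi>0\}$, the spectrum of $w_X-s_X$ lies in $\{\tau\leq\sigma\xi\}$ and the spectrum of $w_Y-s_Y$ lies in $\{\tau\geq\sigma\xi\}$.

Consider first $v_i\overline{v_j}$ with $i\neq j$ in $X$. It contributes to $\{\xi>0\}$ only if $i>j$. The function $\gamma(\xi)-\sigma\xi$ is nonincreasing over the intervals indexed by $X$. So the maximum of $\tau-\sigma\xi$ on $C_i$ is at most its minimum on $C_j$, and $C_i-C_j\subset\{\tau\leq\sigma\xi\}$.

The remaining terms of $w_X-s_X$ are multiples of $(F_j-a_j)\overline{a_j}$ and $(F_j-b_j)\overline{b_j}$. The spectrum of $F_j-a_j$ lies below the chord of $K_j$, and that of $a_j$ lies above it. This chord has slope $\sigma'\leq\sigma$, so the product has spectrum in $\{\tau\leq\sigma'\xi\}$. The same argument applies to $b_j$.

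For $Y$, the function $\gamma(\xi)-\sigma\xi$ is nondecreasing, the chords have slope at least $\sigma$, and the products are $a_j\overline{(F_j-a_j)}$ and $b_j\overline{(F_j-b_j)}$. All inequalities are reversed, and the claim follows.

Thus $\langle\Pi_+(w_X-s_X),w_Y-s_Y\rangle=0$. With $y_1=w_X$ and $y_2=w_Y-s_Y$, we obtain
\begin{equation}\label{e:bil}
\begin{split}
\|U_X\vec g\cdot U_Y\vec g\|_2^2\leq\int w_Xw_Y&=2\Re\langle\Pi_+w_X,w_Y\rangle\\
&=2\Re\big(\langle\Pi_+y_1,s_Y\rangle+\langle s_X,\Pi_+y_2\rangle\big).
\end{split}
\end{equation}
The $v_j$ are orthogonal, so $\|y_1\|_1+\|y_2\|_1\lesssim\|\vec f\|_2^2$.

\subsubsection*{A common majorant}
Let $Q_j$ be the multiplier with symbol $\ind_{\{\xi>0\}}\chi(\xi/(3d_j))$. The $j$-th summand of $s_X$ or $s_Y$ has spectrum in $\{|\xi|\leq d_j\}$. When it is paired as in \eqref{e:bil}, we may therefore replace $\Pi_+$ by $Q_j$. Define
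\[
V=\max_j|Q_jy_1|+\max_j|Q_jy_2|,\qquad W=\big[\M_{\mathrm s}(V^{1/2})\big]^2,
\]
where $\M_{\mathrm s}$ is the strong maximal operator. The function $\max_j|Q_jy|$ is dominated by $\M y$ plus the maximally truncated Hilbert transform of $y$ in $x$. Hence $\|V\|_{1,\infty}\lesssim\|\vec f\|_2^2$. As $\M_{\mathrm s}$ is bounded on $L^{2,\infty}$,
\begin{equation}\label{e:W}
\|W\|_{1,\infty}\lesssim\|\vec f\|_2^2.
\end{equation}

We recall Peetre's inequality \cite[\S\S1.3.1, 1.4.1]{Tri}: if $y\in L^2(\R^2)$ has spectrum in $[-3,3]^2$, then
\[
|y(z+h)|\lesssim(1+|h|)^4\big[\M_{\mathrm s}(|y|^{1/2})(z)\big]^2.
\]
The spectrum of $Q_jy_i$ lies in $[-3d_j,3d_j]\times[-2R,2R]$. Rescaling each variable, we get
\[
|Q_jy_i(z+(x,t))|\lesssim(1+d_j|x|+R|t|)^4W(z).
\]
The kernel $k_j$ decays rapidly at these same scales, and $|F_j|^2\lesssim|k_j|*|g_j|^2$. Therefore $\|F_j\,Q_jy_i\|_2\lesssim\|g_jW\|_2$. By \eqref{e:bil} and Cauchy--Schwarz,
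\begin{equation}\label{e:bil2}
\|U_X\vec g\cdot U_Y\vec g\|_2^2\lesssim\sum_j\|g_j\|_2\|g_jW\|_2\leq\|\vec f\|_2\,\big\||\vec g|W\big\|_2.
\end{equation}

\subsubsection*{The fixed point}
For $\lambda>0$, consider the map $\vec g\mapsto\Phi[W/\lambda]\vec f$ of $\mathcal K$ into itself, where $W$ is built from $\vec g$ as above. Take a weakly convergent sequence in $\mathcal K$. By \eqref{e:cpt}, the corresponding $F_j,a_j,b_j$ converge in $L^2$. They also converge uniformly, since their spectra lie in a fixed compact set. Then $y_1$, $y_2$ and $V$ converge in $L^2$, so $V^{1/2}$ converges in $L^4$ and $W$ converges in $L^2$. By \eqref{e:outer}, the images converge in $L^2$. The map therefore has a fixed point $\vec g$.

By \eqref{e:outer} and \eqref{e:W}, $\|\vec f-\vec g\|_2^2\leq C\lambda^{-1}\|\vec f\|_2^2$, and we take $\lambda=C\eta^{-2}$. Finally $|\vec g|W\leq\lambda|\vec f|$, so \eqref{e:bil2} completes the proof.
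\end{proof}

\section{Lower bounds and concluding remarks}\label{s:low}

A multiplier norm on $L^p$ is at least the norm on $L^2$, so we may assume that $N$ is large.

\subsection{Sharpness for $2\leq p\leq4$}\label{ss:low}
We begin with Meyer's observation; see \cite{Fef}. Let $\nu$ run over the outer normals of a convex polygon $P$, and let $H_\nu$ be the projection onto $\{\zeta\cdot\nu<0\}$. Then
\begin{equation}\label{e:meyer}
\|\{H_\nu f_\nu\}\|_{L^p(\ell^2)}\leq\|T_P:L^p(\R^2)\|\,\|\{f_\nu\}\|_{L^p(\ell^2)}.
\end{equation}
Indeed, if $\zeta_\nu$ is the midpoint of the side with normal $\nu$, then $\ind_P(\zeta_\nu+\zeta/r)$ converges almost everywhere to the symbol of $H_\nu$ as $r\to\infty$. For fixed $r$, these symbols are translates of one dilate of $\ind_P$. So \eqref{e:meyer} follows from the Marcinkiewicz--Zygmund theorem and Fatou's lemma.

Our example combines a Besicovitch set of the type used in \cite{Kei} with long tails. The tails play the role of the radial examples in \cite{KT,CS}.

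Let $\mathcal S$ be the set of $s\in[0,1)$ such that $(s,1)$ is an outer normal of $\mathcal P_N$. It is $N^{-1}$-separated and $\#\mathcal S\simeq N$. Put $m=\lfloor\frac12\log_2N\rfloor$ and $\delta=2^{-m}$. Writing $s=\sum_{i\geq1}s_i2^{-i}$ in binary, define
\[
c_s(t)=s(t-1)+\sum_{i=1}^ms_i2^{-i}\Big(1-\frac im\Big),\qquad Z_s=\{(x,t):|x-c_s(t)|\leq\delta\}.
\]

\subsubsection*{Compression for $0\leq t\leq1$}
In this range $c_s(t)=\sum_{i\leq m}s_i2^{-i}(t-i/m)+O(\delta)$. If $k/m\leq t\leq(k+1)/m$, the digits with $i>k$ contribute at most $2^{1-k}/m$ to this sum. So the slice of $\bigcup_sZ_s$ at height $t$ has length $O(1/m+2^k\delta)$. Averaging over $0\leq k<m$, we see that
\[
K=\bigcup_{s\in\mathcal S}Z_s\cap\{0\leq t\leq1\}\qquad\text{satisfies}\qquad|K|\lesssim\frac1m.
\]

\subsubsection*{Separation for $t\geq2$}
The weights $1-i/m$ are nonnegative and decreasing, so the sum in the definition of $c_s$ is nondecreasing in $s$. Hence $|c_s(t)-c_{s'}(t)|\geq|s-s'|(t-1)$ for $t\geq2$. Since $N\delta\geq2^m$, it follows that
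\[
\sum_s\ind_{Z_s}(x,t)\lesssim\frac{N\delta}t,\qquad2\leq t\leq2^{m+1}.
\]

\subsubsection*{The test functions}
Let $\kappa=\min\{m,\max\{1,(4-p)^{-1}\}\}$, and let $f_s$ be the indicator of $Z_s\cap\{2\leq t\leq2^{\kappa+1}\}$. We have $\int\sum_sf_s(x,t)\dd x\lesssim N\delta$ for every $t$, and $(\kappa+1)(4-p)\leq4$. Therefore
\[
\|\{f_s\}\|_{L^p(\ell^2)}^p\lesssim(N\delta)^{\frac p2}\int_2^{2^{\kappa+1}}t^{\frac{4-p}2}\,\frac{\mathrm dt}t\lesssim(N\delta)^{\frac p2}\kappa.
\]
On $Z_s\cap\{0\leq t\leq1\}$, computing the Hilbert transform along $(s,1)$ gives
\[
|H_{(s,1)}f_s|=\frac1{2\pi}\log\frac{2^{\kappa+1}-t}{2-t}\gtrsim\kappa.
\]
So $\int_K\sum_s|H_{(s,1)}f_s|^2\gtrsim\kappa^2N\delta$. By H\"older's inequality on $K$,
\[
\|\{H_{(s,1)}f_s\}\|_{L^p(\ell^2)}\gtrsim\kappa(N\delta)^{\frac12}m^{\frac12-\frac1p}.
\]
Now \eqref{e:meyer} yields
\[
\|T_{\mathcal P_N}:L^p(\R^2)\|\gtrsim\kappa^{1-\frac1p}m^{\frac12-\frac1p}\simeq\mathsf c_p(N),
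\]
because $\kappa^{1/p-1/4}\simeq1$.

This also proves the optimality in Theorem \ref{t:rest}. If that estimate held with $L$ in place of $\log N$, then \S\ref{ss:int} would give $\|T_{\mathcal P_N}:L^3(\R^2)\|\lesssim L^{1/6}$. Hence $L\gtrsim\log N$.

\subsection{Sharpness for $p>4$}
Let $q=p'$, and inscribe $\mathcal P_N$ in the unit disc $D$. Testing on a fixed Schwartz function whose Fourier transform equals $1$ on $D$, we get
\[
\|T_{\mathcal P_N}:L^q(\R^2)\|\gtrsim\|(\ind_{\mathcal P_N})^\vee\|_q.
\]
Let $\mathcal A=\{\rho<|z|<2\rho\}$ with $\rho$ large. The asymptotics of Bessel functions give $\|(\ind_D)^\vee\|_{L^q(\mathcal A)}\gtrsim\rho^{2/q-3/2}$. Since $|D\setminus\mathcal P_N|\lesssim N^{-2}$, H\"older's inequality and Plancherel's theorem give
\[
\|(\ind_{D\setminus\mathcal P_N})^\vee\|_{L^q(\mathcal A)}\lesssim\rho^{\frac2q-1}N^{-1}.
\]
Taking $\rho=cN^2$ with $c$ small, we obtain the lower bound $N^{4/q-3}=N^{1-4/p}$. The proof of Theorem \ref{t:main} is complete.

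\subsection{Two consequences}
Any $N$ directions are among the outer normals of a convex polygon with at most $N+3$ sides. So \eqref{e:meyer} and Theorem \ref{t:main} bound the vector-valued Hilbert transform along $N$ arbitrary directions by $C\mathsf c_p(N)$ for $4/3\leq p\leq4$. This recovers the sharp Meyer lemma of \cite{ADHPR} and extends it to the endpoints. By \S\ref{ss:low}, the bound is optimal uniformly in $p$.

Next, let $\mathcal C$ be a convex body in the unit disc, let $\varphi$ be a Schwartz function, and let $\varphi_\delta=\delta^{-2}\varphi(\cdot/\delta)$ with $0<\delta\leq\frac12$. Take $N=\lceil\delta^{-2}\rceil$ points on $\partial\mathcal C$, equally spaced in arclength. Their convex hull $P$ satisfies $|\mathcal C\setminus P|\lesssim\delta^2$. So the kernel of the multiplier $\ind_{\mathcal C\setminus P}*\varphi_\delta$ has $L^1$ norm $O_\varphi(1)$, while $\ind_P*\varphi_\delta$ is an average of translates of $\ind_P$. Hence the multiplier $\ind_{\mathcal C}*\varphi_\delta$ has $L^p$ norm $O_\varphi(\mathsf c_p(N))$ for $4/3\leq p\leq4$. At $p=4$ this extends the $\log(1/\delta)$ bound of \cite{CS} for the smoothly mollified disc to all convex bodies.

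\begin{thebibliography}{99}

\bibitem{ADHPR} N. Accomazzo, F. Di Plinio, P. Hagelstein, I. Parissis and L. Roncal, \emph{Directional square functions}, arXiv:2004.06509.

\bibitem{Bou} J. Bourgain, \emph{Bilinear forms on $H^\infty$ and bounded bianalytic functions}, Trans. Amer. Math. Soc. \textbf{286} (1984), 313--337.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{CS} A. Carbery and A. Seeger, \emph{Mollified disc multipliers}, arXiv:2609.32919.

\bibitem{Cor} A. C\'ordoba, \emph{The multiplier problem for the polygon}, Ann. of Math. (2) \textbf{105} (1977), 581--588.

\bibitem{Cot} M. Cotlar, \emph{A unified theory of Hilbert transforms and ergodic theorems}, Rev. Mat. Cuyana \textbf{1} (1955), 105--167.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Diameter-free reverse inequalities and superorthogonality}, arXiv:2609.13105.

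\bibitem{DO} A. M. Davie and B. {\O}ksendal, \emph{Analytic capacity and differentiability properties of finely harmonic functions}, Acta Math. \textbf{149} (1982), 127--152.

\bibitem{DPP} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.

\bibitem{Fef} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. (2) \textbf{94} (1971), 330--336.

\bibitem{Fef2} C. Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. \textbf{15} (1973), 44--52.

\bibitem{Kei} U. Keich, \emph{On $L^p$ bounds for Kakeya's maximal function and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999), 213--221.

\bibitem{KT} C. E. Kenig and P. A. Tomas, \emph{The weak behavior of spherical means}, Proc. Amer. Math. Soc. \textbf{78} (1980), 48--50.

\bibitem{KS} S. V. Kislyakov and A. A. Skvortsov, \emph{Fixed point theorems and Hardy classes}, Zap. Nauchn. Sem. POMI \textbf{512} (2022), 95--115.

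\bibitem{KX} S. V. Kislyakov and Q. Xu, \emph{Real interpolation and singular integrals}, St. Petersburg Math. J. \textbf{8} (1997), 593--615.

\bibitem{RdF} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana \textbf{1} (1985), no.~2, 1--14.

\bibitem{SZ} A. Seeger and S. Ziesler, \emph{Riesz means associated with convex domains in the plane}, Math. Z. \textbf{236} (2001), 643--676.

\bibitem{Tri} H. Triebel, \emph{Theory of function spaces}, Birkh\"auser, Basel, 1983.

\end{thebibliography}
\end{document}
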